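\documentclass[11pt]{amsart}
\usepackage{amssymb}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\di}{\partial}
\newcommand{\dibar}{\overline\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\numberwithin{equation}{section}

\begin{document}
\title[Deformations of complex structures on open manifolds]
{Deformations of complex structures\\ on open manifolds}
\author{Claude}
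\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parametric h-principle for complex structures on open manifolds
of dimension four and six: their inclusion into the space of almost complex
structures is a weak homotopy equivalence. In particular, two complex
structures which are homotopic as almost complex structures are joined by a
path of complex structures. The same holds on every open $2n$-manifold with
the homotopy type of a complex of dimension at most $n+2$. The main step is
to show that a continuous family of holomorphic Haefliger structures of
codimension $n$ on a sphere of dimension at most $n+1$ is locally constant up
to concordance.
\end{abstract}
\maketitle

\section{Introduction}

A smooth manifold $M$ is \emph{open} if none of its components is compact.
We denote by $\cJ(M)$ the space of smooth almost complex structures on $M$,
with the topology of $\cC^\infty$ convergence on compact sets, and by
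$\cI(M)$ the subspace of integrable ones. Two complex structures are
\emph{deformation equivalent} if they are joined by a continuous path in
$\cI(M)$. In low dimensions our main result reads as follows.

\begin{theorem}\label{Main1}
For every open manifold $M$ of real dimension $4$ or $6$ the inclusion
$\cI(M)\hookrightarrow\cJ(M)$ is a weak homotopy equivalence. In particular,
two complex structures on $M$ are deformation equivalent if and only if they
are homotopic as almost complex structures.
\end{theorem}

Openness is essential. There are closed almost complex $4$-manifolds without
complex structures (Van de Ven \cite{V}), and diffeomorphic simply connected
projective surfaces need not be deformation equivalent (Catanese and Wajnryb
\cite{CW}).

The comparison of $\cI(M)$ with $\cJ(M)$ for open manifolds goes back to the
1970s. The existence problem asks whether $\pi_0\cI(M)\to\pi_0\cJ(M)$ is
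onto. It was solved in dimensions $4$ and $6$ by Gromov \cite{G2}, Landweber
\cite{La} and Adachi \cite{A1,A2}, in dimension $8$ by Samuelsen \cite{Sa},
and very recently in all dimensions by Qian and Tang \cite{QT}.

Much less was known about uniqueness. Haefliger's theory \cite{Ha} relates
complex structures on an open $2n$-manifold to lifts of its tangent bundle
to the classifying space $B\Gamma$ of the groupoid of biholomorphic germs of
$\C^n$. By \cite{La,A1} the homotopy fibre of $B\Gamma\to BGL_n(\C)$ is
$n$-connected. This makes $\pi_0\cI(M)\to\pi_0\cJ(M)$ injective when $M$ has
the homotopy type of an $n$-dimensional complex, a condition which already
fails for $S^3\times\R$. Moreover, $B\Gamma$ classifies structures up to
\emph{concordance}, and a deformation need not be a concordance. Thus the
homotopy groups of $B\Gamma$ do not by themselves determine those of
$\cI(M)$.

We prove the following theorem. It contains Theorem \ref{Main1}, since an
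open $2n$-manifold has the homotopy type of a complex of dimension at most
$2n-1$, and $2n-1\le n+2$ for $n\le3$.

\begin{theorem}\label{Main2}
Let $M$ be an open manifold of dimension $2n$ which is homotopy equivalent to
a CW complex of dimension at most $n+2$. Then the inclusion
$\cI(M)\hookrightarrow\cJ(M)$ is a weak homotopy equivalence.
\end{theorem}

No finiteness condition is imposed on $M$. The theorem applies to the smooth
manifold underlying any Stein manifold, to the complement of a point in a
closed simply connected $8$-manifold, and to $X\times\C^{n-2}$ for every
$2n$-manifold $X$ with $n\ge3$. We do not prove the parametric h-principle
for arbitrary open manifolds of dimension $8$ or more; Remark \ref{higher}
explains what is missing.

\begin{example}
Let $M=\C^2\setminus\{0\}$. The almost complex structures inducing a given
orientation form a space homotopy equivalent to the space of maps
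$S^3\to S^2$. By Theorem \ref{Main1} the complex structures inducing this
orientation form a space of the same weak homotopy type. Their deformation
classes correspond bijectively to the integers by the Hopf invariant.
\end{example}

In dimension six the classification is particularly simple.

\begin{corollary}
Let $M$ be an open $6$-manifold such that $H^2(M;\Z)$ has no $2$-torsion.
Two complex structures on $M$ are deformation equivalent if and only if they
induce the same orientation and have the same first Chern class.
\end{corollary}

Indeed, up to homotopy the almost complex structures inducing a given
orientation are the sections of a bundle with fibre
$SO(6)/U(3)=\C\mathbb P^3$. The only nonzero homotopy group of the fibre
below degree $7$ is $\pi_2=\Z$. Hence there is a single obstruction, in
$H^2(M;\Z)$, to a homotopy between two sections, and twice this obstruction
is, up to sign, the difference of the first Chern classes.

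The inclusion $\cI(M)\hookrightarrow\cJ(M)$ is equivariant under
diffeomorphisms. Obstruction theory for the associated bundles therefore
gives the following existence and uniqueness result for families of complex
manifolds.

\begin{corollary}
Let $M$ be as in Theorem \ref{Main2}, and consider a bundle over a CW complex
with fibre $M$ and structure group $\mathrm{Diff}(M)$. Every fibrewise almost
complex structure is homotopic to a fibrewise complex structure, which is
unique up to homotopy through fibrewise complex structures.
\end{corollary}

The main difficulty is that the germ of a complex structure along the
boundary of a cell cannot be deformed and cut off, because of the identity
principle. We replace cutting off by the insertion of a concordance. For
this we show that, on spheres of dimension at most $n+1$, small deformations
of holomorphic Haefliger structures are concordances, continuously in the
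parameter (Corollary \ref{local}). The proof passes to $T\times S^1$, where
$T$ is the $n$-torus, and makes all tori $T\times\{\theta\}$ totally real.
The deformation is then recorded by finitely many biholomorphic maps near
$T\subset\C^n$. Up to a factor independent of the parameter, each of them
splits into two maps which extend across solid tori, and so it contributes
nothing to homology.

The use of totally real submanifolds and their complexifications in this
subject is due to Gromov, Landweber and Adachi. Gaining one dimension by
studying the holonomy of a foliated bundle over the circle is modelled on
the work of Mather and Thurston on smooth foliations \cite{Th}; for
holomorphic structures of codimension one see Haefliger and Sithanantham
\cite{HS}. Families of Haefliger structures were used for parametric
h-principles in symplectic and contact geometry by Laudenbach and Meigniez
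\cite{LM}.

\smallskip
\emph{Organization of the paper.}
In \S2 we introduce families of Haefliger structures and their graphs. Two
analytic lemmas are proved in \S3. The normal form along totally real tori
is obtained in \S4, and it is used in \S5 to show that families on spheres
are locally trivial. In \S6 we extend families across cells. Theorem
\ref{Main2} is proved in \S7.

\section{Preliminaries}

Throughout the paper $P$ denotes a cube $[0,1]^j$, $j\ge0$, and $V$ an open
subset of $P$. If $j=0$ then $\di P=\emptyset$. A map depending on $(x,p)$,
where $p$ is a parameter, is called \emph{smooth} if it is $\cC^\infty$ in
$x$ and all its $x$-derivatives are continuous in $(x,p)$. No
differentiability in $p$ is required.

Let $G$ be an \'etale groupoid. A \emph{$G$-structure} on a space $Z$ is
given by an open cover $\{U_i\}$, continuous maps $f_i$ from $U_i$ to the
space of objects (the \emph{charts}), and continuous maps $\gamma_{ij}$ from
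$U_i\cap U_j$ to the space of arrows, with source $f_j$ and target $f_i$,
such that $\gamma_{ij}\gamma_{jk}=\gamma_{ik}$. Isomorphisms are defined by
changes of charts in the usual way. Structures can be pulled back by
continuous maps, and they can be glued along compatible isomorphisms over
open covers and over locally finite closed covers. (In the latter case one
composes a chart with a local representative of the gluing germ, so that the
charts agree on the intersection.) A \emph{concordance} is a structure on
$Z\times[0,1]$. By Haefliger's theorem \cite{Ha}, concordance classes of
$G$-structures on a polyhedron $Z$ correspond to homotopy classes of maps
$Z\to BG$. We use for $BG$ the fat realization of the nerve \cite{Se}.

Let $\Gamma_V$ be the groupoid, with space of objects $V\times\C^n$ and with
the sheaf topology, of germs of maps
\[
(p,z)\longmapsto(p,\gamma(p,z)),
\]
where $\gamma$ is continuous, holomorphic in $z$, and $\di_z\gamma$ is
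invertible. If $V$ is a point we write $\Gamma$. A \emph{family on $X$ over
$V$} is a $\Gamma_V$-structure on $X\times V$ whose charts have the form
$(x,p)\mapsto(p,f_i(x,p))$; we record only the maps $f_i$. Families can be
pulled back by continuous maps of the form
$(x',p')\mapsto(h(x',p'),r(p'))$. A family is \emph{constant} if it is pulled
back from a $\Gamma$-structure on $X$. A concordance of families is a family
on $X\times[0,1]$.

The matrices $\di_z\gamma_{ij}$ define the \emph{normal bundle} of a family,
a complex vector bundle of rank $n$ on $X\times V$. A \emph{framing} is a
trivialization of this bundle. The \emph{trivial} framed family has the
single chart $f=0$ and the standard framing.

Fix $p_0\in V$. Let $\Gamma_0$ be the restriction of $\Gamma_V$ to the
objects $\{p_0\}\times\C^n$. This is an \'etale groupoid over $\C^n$, whose
arrows are germs in both variables $(p,z)$. Regarding a germ as independent
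of $p$, and setting $p=p_0$, gives homomorphisms
\[
\iota\colon\Gamma\to\Gamma_0,\qquad \ev\colon\Gamma_0\to\Gamma,\qquad
\ev\circ\iota=\id.
\]
A family on $X$ restricts to a $\Gamma_0$-structure on $X=X\times\{p_0\}$,
its \emph{germ at $p_0$}. The normal bundle of a $\Gamma_0$-structure is that
of its image under $\ev$.

We shall use the following version of Haefliger's graph construction. Let
$F=(f_i,\gamma_{ij})$ be a family on a locally compact polyhedron $X$ over
$P$. Suppose that its normal bundle is identified, as a real bundle, with
$E\times P$ for a vector bundle $E$ on $X$. This means that we have real
linear isomorphisms $A_i(x,p)\colon\C^n\to E_x$ with
$A_i\,\di_z\gamma_{ij}=A_j$. We may assume that the cover is locally finite.
Sections of a sheaf over a subset of a metrizable space extend to a
neighbourhood. Hence the germs $\gamma_{ij}$ are represented, near the graph
of $f_j$ in $X\times P\times\C^n$, by maps $\gamma_{ij}(p,z)$ which are
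locally independent of $x$ and satisfy the cocycle condition. Choose a
partition of unity $\chi_i$ subordinate to the cover, and put
\begin{equation}\label{ell}
\ell_j(x,p,z)=\sum_i\chi_i(x,p)\,A_i(x,p)
\bigl(\gamma_{ij}(p,z)-f_i(x,p)\bigr)\in E_x.
\end{equation}
Then $\ell_j=\ell_k\circ\gamma_{kj}$, and at $z=f_j(x,p)$ we have $\ell_j=0$
and $\di_z\ell_j=A_j$. Let $e_j(x,p,\cdot)$ be the local inverse of
$\ell_j(x,p,\cdot)$. After shrinking the cover, the $e_j$ are the charts of a
family $\wt F$ on a neighbourhood $W\subset E$ of the zero section, with
transition germs $\gamma_{ij}$. Its restriction to the zero section is $F$.

The same formula applies to a $\Gamma_0$-structure on a compact polyhedron.
In that case $\chi_i$, $A_i$ and $f_i$ depend only on $x$, and we obtain a
family $\wt F$ over a neighbourhood of $p_0$ whose germ along the zero
section is the given structure.

\begin{lemma}\label{germs}
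Let $X$ be a compact polyhedron.
\begin{itemize}
\item[(a)] Every $\Gamma_0$-structure on $X$ is the germ of a family over a
neighbourhood of $p_0$.
\item[(b)] Two families on $X$ whose germs at $p_0$ are concordant are
concordant over a neighbourhood of $p_0$.
\item[(c)] Every framed family on a point is isomorphic to the trivial one.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) has just been proved. For (b), let $\wt F$ be the graph of a
$\Gamma_0$-structure $(f_i,\gamma_{ij})$, and let $F'$ be any family whose
germ is isomorphic to this structure. Refine the cover and compose the charts
of $F'$ with representatives of the isomorphism. Then $F'$ has charts
$f'_j(x,p)$ with $f'_j(x,p_0)=f_j(x)$, and by compactness its transition
germs are those of $\gamma_{ij}$ for $p$ near $p_0$. Thus
$s(x,p)=\ell_j(x,p,f'_j(x,p))$ is a well defined section of $E$ which
vanishes for $p=p_0$, and $F'=s^*\wt F$. The sections $ts$, $t\in[0,1]$, give
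a concordance from $F'$ to the restriction of $\wt F$ to the zero section.
This proves (b) for isomorphic germs. In general we apply (a) to a
concordance of the germs, and the special case to its two ends.

In (c) we take $E=\C^n$, with complex linear $A_i$ given by the framing. The
maps (\ref{ell}) are then arrows of $\Gamma_V$, and they form the required
isomorphism.
\end{proof}

\begin{lemma}\label{graph}
Suppose that $X$ and $E$ above are smooth. There is a family $\wt F$ on a
neighbourhood $W\subset E$ of the zero section whose charts $e_j(x,p,v)$ are
smooth and are local diffeomorphisms in the fibre variable $v$, such that:
\begin{itemize}
\item[(a)] the restriction of $\wt F$ to the zero section is concordant to
$F$;
\item[(b)] $\di_ve_j(x,p,0)$ is as close as desired to $A_j(x,p)^{-1}$ in the
fine topology;
\item[(c)] if the $f_j$ and $A_j$ are smooth for $p$ near $\di P$, then
$e_j(x,p,0)=f_j(x,p)$ and $\di_ve_j(x,p,0)=A_j(x,p)^{-1}$ for $p$ near
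$\di P$.
\end{itemize}
The analogue of {\rm(a)} holds for the germ at $p_0$ if we begin with a
$\Gamma_0$-structure on a compact manifold.
\end{lemma}

\begin{proof}
Choose the $\chi_i$ smooth, and replace $f_i$ and $A_i$ in (\ref{ell}) by
close smooth approximations, leaving them unchanged near $\di P$ in case (c).
The new maps $\ell'_j$ are smooth. They still satisfy
$\ell'_j=\ell'_k\circ\gamma_{kj}$, since this identity uses only the cocycle
condition. The maps $\ell'_j\circ e_j$ therefore form a single fibre
preserving map, which is $\cC^1$-close to the identity on each fibre. Hence
the $\ell'_j$ have compatible inverses near the zero section, and we take
these as the new charts. The new zero section corresponds to a small section
of the old graph, which gives (a). Parts (b) and (c) are clear.
\end{proof}

For each $p$ the charts in Lemma \ref{graph} are submersions to $\C^n$ with
holomorphic transition maps. They define a transversely holomorphic foliation
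$\cF_p$ of $W$, whose normal bundle $\nu\cF_p$ is a complex bundle.

Let $M$ be a manifold of dimension $2n$. A smooth bundle map
$\Phi\colon TM\to TW$ is a \emph{formal transversal} to $\cF_p$ if it induces
isomorphisms from the fibres of $TM$ to those of $\nu\cF_p$. It then pulls
back the complex structure of $\nu\cF_p$ to an almost complex structure on
$M$. We call $\Phi$ \emph{genuine} if $\Phi=d\varphi$ for a smooth map
$\varphi\colon M\to W$. In this case the induced structure is integrable,
with charts $e_j\circ\varphi$.

\begin{theorem}[Gromov \cite{G1}, Phillips \cite{Ph}]\label{GP}
Let $M$ be open. Let $\Phi_p$, $p\in P$, be a continuous family of formal
transversals to $\cF_p$ which are genuine for $p$ near $\di P$. Then this
family can be deformed to a family of genuine transversals, through families
of formal transversals which are genuine for $p\in\di P$.
\end{theorem}

This is Gromov's theorem on open invariant differential relations, in its
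fibred form. Its proof by parametric holonomic approximation
\cite[\S3.1, \S6.2, \S7.2]{EM} uses only that the relation is open in
$P\times J^1(M,W)$ and is invariant under $\mathrm{Diff}(M)$ for each $p$.

\section{Two lemmas on families of holomorphic maps}

The first lemma is a continuous version of results of Nijenhuis and Woolf
\cite{NW} and of Hamilton \cite{Ham}. We include a short proof.

\begin{lemma}\label{coordinates}
Let $\rho$ be a smooth strongly plurisubharmonic function on an open set
$U\subset\C^n$, and assume that $\Omega=\{\rho<c\}$ is relatively compact in
$U$. Let $J_p\in\cI(U)$, $p\in V$, be a continuous family such that $J_{p_0}$
is the standard structure. Then for $p$ near $p_0$ there are
$J_p$-holomorphic maps $w_p\colon\Omega\to\C^n$, depending continuously on
$p$ in the $\cC^\infty$ topology, with $w_{p_0}=\id$.
\end{lemma}

\begin{proof}
Shrink $V$ so that $\rho$ is strongly $J_p$-plurisubharmonic on
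$\overline\Omega$ for all $p\in V$. Then $\Omega$ and the smaller sublevel
sets of $\rho$ are Stein for $J_p$, and they are Runge in $(\Omega,J_p)$
\cite[\S5.2]{Ho}. The space $\cH(p)$ of $J_p$-holomorphic maps
$\Omega\to\C^n$ is a closed linear subspace of the Fr\'echet space
$\cC^\infty(\Omega,\C^n)$. We claim that $p\mapsto\cH(p)$ is lower
semicontinuous.

Let $f\in\cH(p)$, $p_\nu\to p$, and $c'<c''<c$. The forms
$\dibar_{J_{p_\nu}}f$ tend to zero in $\cC^\infty$ on $\{\rho\le c''\}$. Let
$\omega_\nu$ be the K\"ahler form $i\di\dibar\rho$ of $J_{p_\nu}$. There is a
constant $C$, independent of $\nu$, with
$C\omega_\nu+\mathrm{Ric}(\omega_\nu)\ge\omega_\nu$ on this set.
H\"ormander's estimate with the weight $C\rho$ \cite[Ch.\ VIII, \S6]{De}
gives solutions of
\[
\dibar_{J_{p_\nu}}v_\nu=\dibar_{J_{p_\nu}}f\quad\text{on }\{\rho<c''\}
\]
which tend to zero in $L^2$. The interior elliptic estimates are uniform in
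$\nu$, so $v_\nu\to0$ in $\cC^\infty$ on $\{\rho\le c'\}$. By the Runge
property, $f-v_\nu$ can be approximated on $\{\rho\le c'\}$ by elements of
$\cH(p_\nu)$. This proves the claim.

Lower semicontinuity persists if we replace $\cH(p_0)$ by $\{\id\}$. By
Michael's theorem \cite{Mi}, a lower semicontinuous map from a paracompact
space to the nonempty closed convex subsets of a Fr\'echet space has a
continuous selection. This selection is $w_p$.
\end{proof}

Applied to small balls, the lemma shows that a continuous family
$J_p\in\cI(M)$, $p\in V$, has local holomorphic coordinates depending
continuously on $p$. These are the charts of a family on $M$ over $V$, with
normal bundle $(TM,J_p)$. We call it the \emph{tautological family}. All of
its charts are smooth.

We fix the following notation:
\begin{gather*}
T=\{z\in\C^n\colon|z_1|=\dots=|z_n|=1\},\qquad
\tau(z)=(1/z_1,z_2,\dots,z_n),\\
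\Sigma=\{z\in\C^n\colon|z_1|\le1,\ |z_2|=\dots=|z_n|=1\}.
\end{gather*}
Thus $T=\di\Sigma$ and $\tau(T)=T$. The next lemma is a nonlinear Laurent
decomposition. For splittings of this kind on general Cartan pairs see
Forstneri\v c \cite[Theorem 4.1]{F}.

\begin{lemma}\label{splitting}
Let $h_p$, $p\in V$, be a continuous family of holomorphic maps from a fixed
neighbourhood of $T$ to $\C^n$, with $h_{p_0}=\id$. For $p$ near $p_0$ there
are continuous families $\alpha_p,\beta_p$ of holomorphic maps from a fixed
neighbourhood of $\Sigma$ to $\C^n$ such that $\alpha_{p_0}=\beta_{p_0}=\id$
and
\[
h_p\circ\alpha_p=\tau\circ\beta_p\circ\tau\quad\text{near }T.
\]
\end{lemma}

\begin{proof}
Let $A_\delta=\{z\colon e^{-\delta}<|z_i|<e^\delta\text{ for all }i\}$. Choose
$\delta>0$ so that $c_p=h_p-\id$ is defined near $\overline A_{3\delta}$. Let
$\mathfrak B$ be the Banach space of bounded holomorphic maps
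$A_\delta\to\C^n$. The Laurent expansion in $z_1$ gives bounded projections
$\pi^\pm$ on $\mathfrak B$ with $\pi^++\pi^-=\id$. The map $\pi^+u$ extends
holomorphically across $z_1=0$, and $\pi^-u$ extends across $z_1=\infty$.

Fix $r>0$ such that the closed $r$-neighbourhood of $A_\delta$ lies in
$A_{2\delta}$. As $p\to p_0$, the map $c_p$ and its derivative tend to zero
uniformly on $A_{2\delta}$. Hence for $p$ near $p_0$ the map
\[
a\longmapsto-\pi^+\bigl(c_p\circ(\id+a)\bigr)
\]
is a contraction of the closed $r$-ball of $\mathfrak B$. Its fixed point
$a_p$ is continuous in $p$, and $a_{p_0}=0$. Put $\alpha_p=\id+a_p$ and
$b_p=\pi^-(c_p\circ\alpha_p)$. Then $\alpha_p$ is holomorphic near $\Sigma$,
and
\[
h_p\circ\alpha_p=\id+a_p+c_p\circ\alpha_p=\id+b_p.
\]
Write $z=(z_1,z')$ and $b_p=(b_{p,1},b'_p)$. The map
$\beta_p=\tau\circ(\id+b_p)\circ\tau$ is given by
\[
\beta_p(z)=\left(\frac{z_1}{1+z_1\,b_{p,1}(1/z_1,z')},\
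z'+b'_p(1/z_1,z')\right).
\]
It is holomorphic near $\Sigma$ when $b_p$ is small, and $\beta_{p_0}=\id$.
\end{proof}

\section{A normal form along totally real tori}

We write $S^1=\R/\Z$.

\begin{lemma}\label{normalform}
Every $\Gamma_0$-structure on $T\times S^1$ with trivial normal bundle is
concordant to a structure of the following form. There are numbers
$0=\theta_0<\theta_1<\dots<\theta_m=1$ such that, with indices taken modulo
$m$:
\begin{itemize}
\item[(i)] on $T\times[\theta_{a-1},\theta_a]$ the structure has a single
chart $f_a$, and $f_a(z,\theta_a)=z$;
\item[(ii)] along $T\times\{\theta_a\}$ the transition from $f_a$ to
$f_{a+1}$ is given by the germs at the points $(p_0,z)$ of a continuous
family $g_{a,p}$ of injective holomorphic maps from a fixed neighbourhood of
$T$ to $\C^n$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $X=T\times S^1$. Lemma \ref{graph} gives a family $\wt F$, and foliations
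$\cF_p$, on a neighbourhood $W$ of the zero section in $X\times\C^n$. If
$\varphi\colon X\to W$ is homotopic to the zero section, then the germ of
$\varphi^*\wt F$ is concordant to the given structure. We shall choose
$\varphi$ suitably.

\emph{Step 1: making the tori totally real.}
Call a map $T\to W$ \emph{totally real} if its differential sends a basis of
each tangent space of $T$ to vectors whose images in $\nu\cF_{p_0}$ are
linearly independent over $\C$. This is an open first order relation. If the
images of $n-1$ basis vectors are prescribed, the admissible images of the
last one form either the empty set or the complement of a linear subspace of
real codimension two. So the relation is ample. By Gromov's convex
integration theorem (\cite{G2}, \cite[\S18.4]{EM}), the inclusion of its
solutions into its formal solutions is a weak homotopy equivalence.

The tangent bundle of $T$ is trivial, and so is $\nu\cF_{p_0}$ along the zero
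section. Thus the zero section carries a loop of formal solutions, indexed by
$\theta\in S^1$. Consequently it is homotopic to a map
$\varphi\colon X\to W$ such that $\varphi(\cdot,\theta)$ is a continuous loop
of totally real maps.

\emph{Step 2: complexification.}
The maps $(x,v)\mapsto(x,e_j(x,p_0,v))\in X\times\C^n$ are local coordinates
on $W$. The changes of these coordinates have locally the form
$(x,z)\mapsto(x,\gamma_{ij}(p_0,z))$, so they define a real analytic
structure on $W$. By Grauert's embedding theorem \cite{Gr} we may approximate
$\varphi$, together with its derivatives along $T$, by a real analytic map.
Total reality is preserved, and so we assume that $\varphi$ is real analytic.

Write $\varphi=(\xi,u_j)$ in the above coordinates. The maps $u_j(z,\theta)$
extend holomorphically in $z$ to neighbourhoods in $\C^n$, and the relations
$u_i=\gamma_{ij}(p_0,u_j)$ persist by the identity principle. Total reality
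says that $\di_zu_j$ is invertible along $T$. Consider the tubes
\[
\Omega_c=\{z\in(\C^*)^n\colon\rho(z)<c\},\qquad
\rho(z)=\sum_{i=1}^n(\log|z_i|)^2.
\]
The function $\rho$ is strongly plurisubharmonic. For small $c>0$ the formula
\[
\Phi(z,\theta)=\bigl(\xi(z_1/|z_1|,\dots,z_n/|z_n|,\theta),\
u_j(z,\theta)\bigr)
\]
defines a smooth extension $\Phi\colon\Omega_c\times S^1\to W$ of $\varphi$.
Each map $\Phi(\cdot,\theta)$ is transverse to $\cF_{p_0}$ and induces the
standard complex structure on $\Omega_c$.

\emph{Step 3: the charts.}
Choose $0<c_1<c_2<c_3<c$. For $p$ near $p_0$, all maps $\Phi(\cdot,\theta)$
are transverse to $\cF_p$ on $\overline\Omega_{c_3}$. They induce complex
structures $J_{p,\theta}$ on $\Omega_{c_3}$, with $J_{p_0,\theta}$ standard.
The foliation $\Phi^*\cF_p$ has one dimensional leaves transverse to the
slices $\Omega_{c_3}\times\{\theta\}$. Its holonomy
$\psi^p_{\theta,\theta'}$ from the slice $\theta$ to the slice $\theta'$ is
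the flow of a vector field depending continuously on $p$. Where it is
defined, it is a biholomorphism from $J_{p,\theta}$ to $J_{p,\theta'}$.

Choose the subdivision $\theta_a$ so fine that
$\psi^{p_0}_{\theta,\theta_a}$ is defined on $\overline\Omega_{c_1}$ and maps
it into $\Omega_{c_2}$ whenever $\theta\in[\theta_{a-1},\theta_a]$. The same
then holds for $p$ near $p_0$. Lemma \ref{coordinates} gives continuous
families of $J_{p,\theta_a}$-holomorphic maps
$w_{a,p}\colon\Omega_{c_2}\to\C^n$ with $w_{a,p_0}=\id$. On any fixed compact
set they are embeddings for $p$ close to $p_0$. Hence
\[
F_a(z,\theta,p)=w_{a,p}\bigl(\psi^p_{\theta,\theta_a}(z)\bigr)
\]
is a chart of the family $\Phi^*\wt F$ on
$\Omega_{c_1}\times[\theta_{a-1},\theta_a]$. The transition from $F_a$ to
$F_{a+1}$ on the slice $\theta_a$ is
\[
g_{a,p}=F_{a+1}(\cdot,\theta_a,p)\circ w_{a,p}^{-1},
\]
which is holomorphic and injective on a fixed neighbourhood of $T$.
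Restricting to $T\times S^1$ and taking the germ at $p_0$ gives (i) and (ii).
\end{proof}

\section{Local triviality of families on spheres}

The following is the central result of the paper.

\begin{theorem}\label{rigidity}
The spaces $B\Gamma$ and $B\Gamma_0$ are simply connected, and
\[
\iota_*\colon\pi_k(B\Gamma)\longrightarrow\pi_k(B\Gamma_0)
\]
is an isomorphism for $k\le n+1$.
\end{theorem}

\begin{proof}
Write $B=B\Gamma$ and $B_0=B\Gamma_0$. Both spaces are path connected and
contain the space of objects $\C^n$, and $\ev$ retracts $B_0$ onto $B$. We
first prove two assertions about maps of tori $T^k=(S^1)^k$.

\smallskip
(A) \emph{If $k\le n$, every map $T^k\to B_0$ with trivial normal bundle is
null-homotopic.}

Compose the map with the projection $T\times S^1\to T^k$ onto the first $k$
factors of $T$, and apply Lemma \ref{normalform}. On $T\times\{\theta_1\}$
the resulting structure has a single chart. Its classifying map therefore
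factors through $\C^n$ and is null-homotopic. Restriction to a section
$T^k\subset T\times\{\theta_1\}$ of the projection proves (A).

Complex vector bundles on the circle are trivial. So (A) shows that $B_0$,
and hence its retract $B$, is simply connected.

\smallskip
(B) \emph{Every map $T\times S^1\to B_0$ with trivial normal bundle sends the
fundamental class into $\iota_*H_{n+1}(B)$.}

A continuous map $y$ from $T$ to the space of arrows of $\Gamma_0$ defines a
map $T\times[0,1]\to B_0$ with both ends in $\C^n$, and thus a class
\[
\sigma(y)\in H_{n+1}(B_0,\C^n)=H_{n+1}(B_0).
\]
This class has three properties.
\begin{itemize}
\item[(1)] If $y$ and $y'$ are pointwise composable, then
$\sigma(yy')=\sigma(y)+\sigma(y')$. This follows from the map
$T\times\Delta^2\to B_0$ given by the $2$-simplices $(y,y')$ of the nerve.
\item[(2)] If $y$ extends continuously to $\Sigma$, then $\sigma(y)=0$,
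since $\sigma(y)$ depends only on $y_*[T]$.
\item[(3)] If $y$ takes values in $\iota(\Gamma)$, then
$\sigma(y)\in\iota_*H_{n+1}(B)$.
\end{itemize}
For a family $u=(u_p)$ of locally biholomorphic maps near $T$, let $[u]$ be
the map which sends $z\in T$ to the germ of $u$ at $(p_0,z)$.

We may assume that the structure in (B) has the form in Lemma
\ref{normalform}. Its classifying map consists of the maps $f_a$ into $\C^n$,
with the cylinder of $[g_a]$ inserted at $\theta_a$. The fundamental class is
thus sent to $\pm\sum_a\sigma([g_a])$. Fix $a$, and write
$g_{a,p}=g_{a,p_0}\circ h_p$. By (1) and (3) it suffices to show that
$\sigma([h])\in\iota_*H_{n+1}(B)$.

Lemma \ref{splitting} gives $h\circ\alpha=\tau\circ\beta\circ\tau$. The maps
$h$, $\alpha$, $\beta$ are the identity at $p_0$, so (1) yields
\[
\sigma([h])+\sigma([\alpha])=
\sigma([\tau]\circ\tau|_T)+\sigma([\beta]\circ\tau|_T)+\sigma([\tau]).
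\]
The maps $[\alpha]$ and $[\beta]$ extend to $\Sigma$. Hence
$\sigma([\alpha])=0$ and
$\sigma([\beta]\circ\tau|_T)=-\sigma([\beta])=0$. The other two terms on the
right lie in $\iota_*H_{n+1}(B)$ by (3). This proves (B).

\smallskip
Since $B$ is a retract of $B_0$, the group $\pi_k(B_0,B)$ is identified with
the kernel of $\ev_*\colon\pi_k(B_0)\to\pi_k(B)$. We show by induction that
it vanishes for $k\le n+1$. Let $2\le k\le n+1$, and assume the vanishing in
lower degrees. By the relative Hurewicz theorem, $\pi_k(B_0,B)$ injects into
$H_k(B_0,B)$. Let $f\colon S^k\to B_0$ represent an element of the kernel of
$\ev_*$. Its normal bundle is trivial. Compose $f$ with a map $T^k\to S^k$ of
degree one. By (A) if $k\le n$, and by (B) if $k=n+1$, the class $f_*[S^k]$
vanishes in $H_k(B_0,B)$. Hence $f$ is null-homotopic.
\end{proof}

\begin{corollary}\label{local}
Let $F$ be a family on $S^k$ over $V$, where $0\le k\le n+1$. Every point of
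$V$ has a neighbourhood over which $F$ is concordant to a constant family.
\end{corollary}

\begin{proof}
Let $f\colon S^k\to B\Gamma_0$ classify the germ of $F$ at $p_0$. By Theorem
\ref{rigidity} it is homotopic to $\iota\circ\ev\circ f$, which classifies
the germ of a constant family. Apply Lemma \ref{germs}(b).
\end{proof}

\section{Extending a family across a cell}

Let $D=D^k$ be the closed unit ball in $\R^k$ and $S=\di D$. Let $F$ be a
family on $S$. A \emph{filling} of $F$ over an open set of parameters is a
family on $D$ over that set, together with an isomorphism of its restriction
to $S$ with $F$. Two fillings \emph{agree} if they are isomorphic compatibly
with these boundary isomorphisms. If $F$ is framed, a \emph{framed filling}
is a filling with a framing which extends that of $F$.

\begin{lemma}\label{lifting}
Let $1\le k\le n+2$, and put
\[
Q=P\times[0,1],\qquad R=(P\times\{0\})\cup(\di P\times[0,1]).
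\]
Let $F$ be a framed family on $S$ over $Q$. Every framed filling of $F$ over
a neighbourhood of $R$ agrees near $R$ with a framed filling over $Q$.
\end{lemma}

\begin{proof}
We first disregard the framings. By Corollary \ref{local} we can subdivide
$P$ into cubical cells $\kappa$, and $[0,1]$ into intervals $[t_i,t_{i+1}]$,
so that each cell $C=\kappa\times[t_i,t_{i+1}]$ lies in an open set over
which $F$ is concordant to a constant family. We add the cells with
$\kappa\not\subset\di P$ to $R$ one at a time, in the order of increasing
$i$, and for fixed $i$ in the order of increasing dimension. Each cell $C$
meets the union $Y$ of $R$ and the earlier cells in the contractible set
\[
R_C=(\kappa\times\{t_i\})\cup(\di\kappa\times[t_i,t_{i+1}]).
\]
Suppose that we have a filling $F^0$ near $Y$. It suffices to find a filling
near $C$ which agrees with $F^0$ near $R_C$, since the two then glue to a
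filling near $Y\cup C$.

Let $G$ be a concordance from $F$ to a constant family $H$ over an open set
$U\supset C$. Let $V\subset U$ be an open neighbourhood of $R_C$ over which
$F^0$ is defined. Denote by $D_s$ the ball of radius $s$. Placing $F^0$ on
$D_1$ and $G$ on the annulus $\{1\le|x|\le2\}$ gives a family $\wh F$ on
$D_2$ over $V$, with boundary $H$.

Choose a small closed polyhedral neighbourhood $N\subset V$ of $R_C$ such
that $N\cap C$ is contractible. Then $C$ retracts onto $N\cap C$, so the
inclusion of $N$ extends to a map $N\cup C\to V$. Since $V$ is an absolute
neighbourhood retract, there is a further extension. We obtain a map
$r\colon U'\to V$, defined on an open set $C\subset U'\subset U$, which is
the identity on an open neighbourhood $V_1$ of $R_C$.

Pull $\wh F$ back by $r$ in the parameter. As $H$ is constant, the resulting
family on $D_2$ over $U'$ still has boundary $H$. Attach the reversed
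concordance $G$ on $\{2\le|x|\le3\}$. This gives a family $F^1$ on $D_3$ over
$U'$ with boundary $F$. Identifying $D$ with $D_3$ by dilation, we regard
both $F^0$ and $F^1$ as fillings on $D_3$.

Over $V_1$ we have $F^0=\mu_0^*\wh F$ and $F^1=\mu_1^*\wh F$, where the maps
$\mu_0,\mu_1\colon D_3\to D_2$ are
\[
\mu_0(x)=x/3,\qquad
\mu_1(x)=\begin{cases}x,&|x|\le2,\\ (4-|x|)\,x/|x|,&2\le|x|\le3.\end{cases}
\]
They coincide on $\di D_3$. Choose a continuous function
$\lambda\colon U'\to[0,1]$ which vanishes near $R_C$ and equals $1$ outside a
compact subset of $V_1$. Over $V_1$, pull $\wh F$ back by
\[
(x,q)\longmapsto\bigl((1-\lambda(q))\mu_0(x)+\lambda(q)\mu_1(x),\ q\bigr).
\]
This is a filling of $F$. It agrees with $F^0$ near $R_C$, and with $F^1$
where $\lambda=1$. So it extends by $F^1$ to the required filling over $U'$.

It remains to frame the filling over $Q$. If $N'$ is a thin closed collar of
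$R$, a framing is given on $(S\times Q)\cup(D\times N')$. This set is a
deformation retract of $D\times Q$, and hence the framing extends.
\end{proof}

By a \emph{closed collar} of $\di P$ we mean the complement of a smaller
concentric open cube. (It is empty if $P$ is a point.) Interiors are taken
relative to $P$.

\begin{theorem}\label{extension}
Let $K$ be a locally finite simplicial complex of dimension at most $n+2$,
let $E$ be a complex vector bundle of rank $n$ on $K\times P$, and let $N$ be
a closed collar of $\di P$. Let $F$ be a family on $K$ over a neighbourhood
of $N$ whose normal bundle is identified with $E$. Then there is a family on
$K$ over $P$, with normal bundle identified with $E$, which agrees with $F$
over the interior of $N$, compatibly with these identifications.
\end{theorem}

\begin{proof}
Consider the following assertion.

\smallskip
$(\mathrm C_k)$ \emph{For every cube $P$ and every framed family on $S^{k-1}$
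over $P$, each framed filling over a neighbourhood of $\di P$ agrees near
$\di P$ with a framed filling over $P$.}
\smallskip

If $(\mathrm C_k)$ holds for all $k\le d$, then the theorem holds for
$\dim K\le d$. To see this we extend over the simplices of $K$ in the order
of increasing dimension. Suppose that the family has been constructed on the
boundary of a simplex $\Delta$, and that it agrees there with $F$ over a
neighbourhood of $N$. Trivialize $E$ on $\Delta\times P$, and apply
$(\mathrm C_k)$ on the cube $\overline{P\setminus N}$. Gluing the result to
$F$ gives a family on $\Delta$ over $P$ which agrees with $F$ over a smaller
neighbourhood of $N$. Each simplex has finitely many faces, so the induction
goes through. The families on the simplices glue to the required family on
$K$.

We now prove $(\mathrm C_k)$ for $k\le n+2$ by induction. For $k=0$ the
sphere is empty, and the assertion follows from Lemma \ref{germs}(c). Let
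$k\ge1$, let $F$ be a framed family on $S=S^{k-1}$ over $P$, and let $F^0$ be
a framed filling near $\di P$.

First we extend $F^0$, ignoring the prescribed boundary values. Let
$\chi\colon P\to[0,1]$ equal $1$ near $\di P$ and have compact support in the
set over which $F^0$ is defined. Pull $F^0$ back by
$(x,p)\mapsto(\chi(p)x,p)$. Outside the support of $\chi$ the result comes
from a framed family on a point, so it is trivial by Lemma \ref{germs}(c).
Extending it by the trivial family, we get a framed family $G$ on $D$ over
$P$ which agrees with $F^0$ near $\di P$.

Next we compare the boundary values. Let $Q=P\times[0,1]$, and pull $F$ and
$G$ back by the projection $Q\to P$. Take $G|_S$ near $P\times\{0\}$, and
take $F$ near $(P\times\{1\})\cup(\di P\times[0,1])$. These families agree
near $\di P\times\{0\}$, so they define a framed family on $S$ over a
neighbourhood of $\di Q$. By the induction hypothesis the theorem holds for
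the $(k-1)$-dimensional complex $S$. Hence this family agrees near $\di Q$
with a framed family $F'$ on $S$ over $Q$.

Finally, $G$ is a framed filling of $F'$ near
$R=(P\times\{0\})\cup(\di P\times[0,1])$. Lemma \ref{lifting} gives a framed
filling of $F'$ over $Q$ which agrees with $G$ near $R$. Its restriction to
$P\times\{1\}$ is a framed filling of $F$ which agrees with $F^0$ near
$\di P$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{Main2}]
Let $P$ be a cube of any dimension, and let $J_p\in\cJ(M)$, $p\in P$, be a
continuous family which is integrable for $p\in\di P$. It suffices to deform
it to a family of integrable structures, keeping $J_p$ integrable for
$p\in\di P$ during the deformation. After a reparametrization we may assume
that $J_p$ is integrable for $p$ in a neighbourhood of a closed collar $N$ of
$\di P$. Let $F$ be the tautological family over this neighbourhood, and let
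$E$ be the complex bundle $(TM,J_p)$ on $M\times P$.

\emph{Step 1: a family of Haefliger structures on $M$.}
Triangulate $M$ and let $K$ be the $(n+2)$-skeleton. By the hypothesis on $M$
and cellular approximation, there is a homotopy $h_t\colon M\to M$ with
$h_0=\id$ and $h_1(M)\subset K$. Theorem \ref{extension} gives a family $F_K$
on $K$ over $P$, with normal bundle $E|_{K\times P}$, which agrees with $F$
over the interior of $N$.

Choose a continuous function $\chi\colon P\to[0,1]$ which vanishes near
$\di P$ and equals $1$ outside a compact subset of the interior of $N$. Put
$H(x,p)=(h_{\chi(p)}(x),p)$. The family $H^*F$ over the interior of $N$, and
the family $H^*F_K$ over the interior of $\{\chi=1\}$, agree where both are
defined. They glue to a family $F'$ on $M$ over $P$ which is tautological
near $\di P$. Its normal bundle is $H^*E$. The map $H$ is homotopic to the
identity by a homotopy which is fixed for $p$ near $\di P$. Hence there is an
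isomorphism $H^*E\cong E$ which is the identity for these $p$.

\emph{Step 2: formal transversals.}
Apply Lemma \ref{graph} to $F'$ and the real bundle $TM$. Near $\di P$ the
charts $f_j$ of $F'$ are $J_p$-holomorphic coordinates, and
$A_j=(df_j)^{-1}$, so part (c) applies. We obtain foliations $\cF_p$ on a
neighbourhood $W\subset TM$ of the zero section $s$.

Let $v\colon TM\to TW$ be the bundle map over $s$ which identifies $T_xM$
with the tangent space to the fibre. It is a formal transversal to every
$\cF_p$. By Lemma \ref{graph}(b) and (c), the almost complex structure $J'_p$
which it induces is as close as we wish to $J_p$, and it equals $J_p$ for $p$
in a neighbourhood $V_0$ of $\di P$. The endomorphism
$L_p=\frac12(\id-J'_pJ_p)$ is close to the identity and satisfies
$L_pJ_p=J'_pL_p$. Conjugation by $(1-t)\,\id+tL_p$ is thus a homotopy from
$J_p$ to $J'_p$ which is fixed on $V_0$.

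By Lemma \ref{graph}(c) we may also assume that, for $p\in V_0$, the maps $v$
and $ds$ induce the same isomorphism $TM\to s^*\nu\cF_p$. Indeed, both are
given by $df_j$ in the chart $e_j$. Choose $\lambda\colon P\to[0,1]$ with
support in $V_0$ and equal to $1$ near $\di P$, and set
\[
\Phi_p=\lambda(p)\,ds+(1-\lambda(p))\,v.
\]
This is a family of formal transversals which induces $J'_p$ and is genuine
near $\di P$.

\emph{Step 3: integration.}
Theorem \ref{GP} deforms $\Phi_p$ to a family of genuine transversals,
through formal transversals which are genuine for $p\in\di P$. The induced
almost complex structures give a deformation of $J'_p$ to a family of complex
structures, and they remain integrable for $p\in\di P$. This completes the
proof.
\end{proof}

\begin{remark}\label{higher}
The number $n+2$ enters \S6 and \S7 only through Corollary \ref{local}. If
that corollary holds for spheres of dimension at most $2n-2$, then the same
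proof gives the parametric h-principle on every open $2n$-manifold. We do not
know whether this is so for $n\ge4$. Some restriction on the dimension is
necessary. The transversely holomorphic flows induced on
$S^{2n+1}\subset\C^{n+1}$ by the vector fields
$\sum\lambda_iz_i\,\di/\di z_i$ with $\operatorname{Re}\lambda_i>0$ form a
continuous family. Bott's concordance invariant of such a flow is a fixed
nonzero multiple of $(\sum\lambda_i)^{n+1}/\prod\lambda_i$ \cite{Bo}, and so
it is not locally constant.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A1} M. Adachi, \emph{A note on complex structures on open
manifolds}, J. Math. Kyoto Univ. \textbf{17} (1977), 35--46.

\bibitem{A2} M. Adachi, \emph{Construction of complex structures on open
manifolds}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 222--224.

\bibitem{Bo} R. Bott, \emph{On the Lefschetz formula and exotic
characteristic classes}, Symposia Mathematica X, Academic Press, 1972,
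95--105.

\bibitem{CW} F. Catanese and B. Wajnryb, \emph{Diffeomorphism of simply
connected algebraic surfaces}, J. Differential Geom. \textbf{76} (2007),
177--213.

\bibitem{De} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, Institut Fourier, Grenoble, 2012.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the
h-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem{F} F. Forstneri\v c, \emph{Noncritical holomorphic functions on
Stein manifolds}, Acta Math. \textbf{191} (2003), 143--189.

\bibitem{Gr} H. Grauert, \emph{On Levi's problem and the imbedding of
real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{G1} M. Gromov, \emph{Stable mappings of foliations into manifolds},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 707--734.

\bibitem{G2} M. Gromov, \emph{Convex integration of differential relations.
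I}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 329--343.

\bibitem{Ha} A. Haefliger, \emph{Homotopy and integrability},
Manifolds--Amsterdam 1970, Lecture Notes in Math. 197, Springer, 1971,
133--163.

\bibitem{HS} A. Haefliger and K. Sithanantham, \emph{A proof that
$B\overline\Gamma{}^{\C}_1$ is $2$-connected}, Contemp. Math. \textbf{12}
(1982), 129--139.

\bibitem{Ham} R. S. Hamilton, \emph{Deformation of complex structures on
manifolds with boundary. I. The stable case}, J. Differential Geom.
\textbf{12} (1977), 1--45.

\bibitem{Ho} L. H\"ormander, \emph{An introduction to complex analysis in
several variables}, 3rd ed., North-Holland, 1990.

\bibitem{La} P. S. Landweber, \emph{Complex structures on open manifolds},
Topology \textbf{13} (1974), 69--75.

\bibitem{LM} F. Laudenbach and G. Meigniez, \emph{Haefliger structures and
symplectic/contact structures}, J. \'Ec. polytech. Math. \textbf{3} (2016),
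1--29.

\bibitem{Mi} E. Michael, \emph{A selection theorem}, Proc. Amer. Math. Soc.
\textbf{17} (1966), 1404--1406.

\bibitem{NW} A. Nijenhuis and W. B. Woolf, \emph{Some integration problems in
almost-complex and complex manifolds}, Ann. of Math. \textbf{77} (1963),
424--489.

\bibitem{Ph} A. Phillips, \emph{Smooth maps transverse to a foliation}, Bull.
Amer. Math. Soc. \textbf{76} (1970), 792--797.

\bibitem{QT} C. Qian and Z. Tang, \emph{The Gromov--Landweber--Adachi problem
concerning complex structures on open manifolds}, arXiv:2612.37064.

\bibitem{Sa} F. Samuelsen, \emph{On the homology of $B\Gamma_n^{\C}$ and its
application to complex structures on open manifolds}, arXiv:2504.10610.

\bibitem{Se} G. Segal, \emph{Categories and cohomology theories}, Topology
\textbf{13} (1974), 293--312.

\bibitem{Th} W. Thurston, \emph{Foliations and groups of diffeomorphisms},
Bull. Amer. Math. Soc. \textbf{80} (1974), 304--307.

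\bibitem{V} A. Van de Ven, \emph{On the Chern numbers of certain complex and
almost complex manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{55} (1966),
1624--1627.

\end{thebibliography}

\end{document}
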